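\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newcommand{\W}{\mathcal{W}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}

\begin{document}

\title{Separating Words with $\exp\big(\tilde O(\log^{3/4} n)\big)$ States\\ via Isolation Modulo a Single Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The separating words problem asks how many states a deterministic finite automaton needs in order to accept exactly one of two given distinct words of length at most $n$. The best known upper bound is $n^{1/4}\,\mathrm{polylog}(n)$. We prove that $\exp\big(O((\log n)^{3/4}(\log\log n)^{1/4})\big)$ states suffice, so the answer grows more slowly than every power of $n$. Our starting point is the principle behind Iwen's deterministic sparse Fourier algorithm: each element of a small set of integers is isolated from the others modulo most primes in a suitable range. We build a hierarchy of tests, each of which reduces the candidates for a position in a word to a small set that does not depend on the prime. One counter, modulo one prime, then isolates the correct position at every scale of the hierarchy.
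\end{abstract}

\section{Introduction}

A deterministic finite automaton (DFA) \textbf{separates} two words if it accepts exactly one of them. Let $S(n)$ be the least $s$ such that any two distinct words of length at most $n$ are separated by a DFA with at most $s$ states. An obvious strategy is to walk to a position where the words differ and read the letter there. A small automaton cannot count that far, but it may have other ways to find the position.\\

\noindent\textbf{Motivating Example: finding one occurrence among a few}

Suppose that a word has the letter $1$ at positions $12, 57, 103, 148, 200$, and $0$ elsewhere. Modulo $7$ these positions are $5,1,5,1,4$. An automaton that keeps the time modulo $7$ therefore finds position $200$ by stopping at the first $1$ that it sees at a time congruent to $4$. Such a modulus always exists, because an integer has few prime factors.

\begin{Theorem}\label{thm:iso}
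{\sc Isolation:} At most $K\log_2 M$ primes divide one or more of $K$ given nonzero integers of absolute value at most $M$.
\end{Theorem}

Iwen \cite{Iwen} builds his $K$-majority $k$-strongly selective collections, and from them a deterministic sparse Fourier transform, on this form of the Chinese Remainder Theorem. His point is that \emph{most} primes isolate a given element. This is what we need too, since it lets one prime isolate the chosen elements of many different sets.

Now replace the letter $1$ by a long aperiodic pattern. If we can walk through a copy of the pattern and test it, we can find a chosen copy in a text that is $k$ times longer, with a counter of size $k^{O(1)}$. Walking through the pattern is the same problem at a smaller scale. A new counter at each scale would cost as much as it gains, so we use the same counter at all scales.

Three difficulties arise. The positions that pass a test must lie in a small set that is independent of the prime. Long periodic stretches cannot be counted through. Finally, a test begun at a wrong position may never end, and it must be interrupted without running two large automata side by side.

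\subsection{Separating Words and Related Work}

Goral\v{c}\'{\i}k and Koubek \cite{GK} posed the problem in 1986 and showed that $S(n)$ is $\Omega(\log n)$ and $o(n)$. Robson \cite{Robson} proved $S(n)=O(n^{2/5}\log^{3/5}n)$, and Chase \cite{Chase} proved $S(n)=O(n^{1/3}\log^7 n)$. The logarithmic factor was reduced in \cite{Xu,Kazana}. The strongest bound we know of is $O(n^{1/4}\log^8 n)$, from the recent preprint \cite{Quarter}. (The bound $O(\log^2 n)$ is claimed in \cite{Dumitru}. That argument assumes that a polynomial vanishing at all roots of unity of order at most $K$ vanishes at all $\mathrm{lcm}(1,\dots,K)$-th roots of unity, which is false.) See \cite{DESW} for a survey. We prove the following, over any finite alphabet.

\begin{Theorem}\label{thm:main}
$S(n)\le \exp\big(O\big((\log n)^{3/4}(\log\log n)^{1/4}\big)\big)$.
\end{Theorem}

Several ingredients have earlier sources. Demaine, Eisenstat, Shallit and Wilson \cite{DESW} apply Theorem~\ref{thm:iso} at one scale to words of small Hamming distance. Robson and Chase use the fact that copies of an aperiodic pattern are far apart, and let one cycle of states both keep time and check a pattern. Testing a pattern at a few letters chosen by halving is Vishkin's deterministic sampling \cite{Vishkin}. Lemma~\ref{lem:runs}(a) is a weak form of a theorem of Mignosi, Restivo and Salemi \cite{MRS}.

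Our contributions are:
\begin{enumerate}
\item Theorem~\ref{thm:main}, which shows that the exponent of $n$ in the separating words problem is $0$.
\item As a consequence, by the equivalence described in \cite{BKSS}, a lower bound on identities. Every nontrivial identity of the semigroup of all maps on $s$ points has length at least $\exp\big(\Omega((\log s)^{4/3}/(\log\log s)^{1/3})\big)$.
\end{enumerate}

Section~\ref{sec:prelim} fixes parameters and treats periodicity. Section~\ref{sec:samples} constructs samples with few matches, and Section~\ref{sec:markers} turns them into tests. Section~\ref{sec:sep} assembles the automaton and chooses the prime. The appendix proves that the automaton is correct.

\section{Preliminaries}
\label{sec:prelim}

Fix distinct words $X,Y$ and a new letter $\#$, and let $Z=X\#Y\#$. From now on $n=|Z|$, and $n$ is large. For a small absolute constant $\gamma>0$ put
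$$\lambda=\lceil\log_2 n\rceil,\qquad D=\lfloor \gamma(\lambda/\log\lambda)^{1/4}\rfloor,\qquad k=2\lceil n^{1/D}/2\rceil,$$
$$\tau_h=k^h,\qquad E=k^4,\qquad R_s=\lambda^{6s},\qquad R^*=R_{2D+2}.$$
We choose $\gamma$ so that every quantity $\lambda^{O(D^3)}$ below is less than $k$. Note that $\tau_{D-1}\le n/2$ and $\tau_D\ge n$.

Position $t$ of a word $V$ is the place after its $t$-th letter, and $V(a,b]$ is the factor between positions $a$ and $b$. A \textbf{located} word has its positions renumbered by a translation. We write $v^\infty$ for the left-infinite word $\cdots vvv$. A word is primitive if it is not a proper power, and its conjugates are its cyclic shifts. We use the Fine--Wilf theorem \cite{FW}: a word with periods $\pi,\pi'$ and length at least $\pi+\pi'$ has period $\gcd(\pi,\pi')$.

A \textbf{high power} is a word $w^E$ with $w$ primitive, and $w$ is its root. A position is \textbf{free} if no high power ends there. A word \textbf{ends freely} if its last position is free, in which case all its suffixes end freely. A primitive word $v$ is \textbf{good} if $v^2$ ends freely.

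Let $\W_0$ be the class of words of length at most $k^3$. For $j\ge1$ let $\W_j$ be the class of concatenations of at most $k^3$ \textbf{pieces}, each having a period at most $\tau_j$. These classes increase with $j$ and are closed under taking factors. Every word of length at most $k^3\tau_j$ is in $\W_j$.

\begin{Lemma}\label{lem:runs}
(a) Every primitive word has a good conjugate. If $v$ is good, no high power with root shorter than $v$ ends where a copy of $v^2$ ends. In particular $v^m$ ends freely for $m<E$.

(b) Suppose no position of $V$ in $[t_0,t_1]$ is free. Among the high powers ending there take one with the longest root, of length $\pi$. Extend it to a maximal interval $(s,b]$ of period $\pi$. Then $s+(E-2)\pi<t_0\le b$, and high powers ending in $(b,t_1]$ have roots of length at most $\pi/2$.

(c) Let $1\le h\le D$ and $t_0\le k^2\tau_h/2$, and suppose no position in $[t_0,|V|)$ is free. Then $V\in\W_{h-1}$. The \textbf{tail} $V(t_0,|V|]$ is a concatenation of at most $\lambda+1$ words with periods at most $\tau_{h-1}$, and is empty if $h=1$.

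(d) High powers in a word of $\W_j$ have roots of length at most $\tau_j$. There are none if $j=0$.
\end{Lemma}

\begin{proof}
(a) A high power with a shorter root cannot contain $v^2$, by Fine--Wilf. This gives the last two claims. For the first, use induction on the length of the primitive word $u$. If no conjugate is good, then a high power with root shorter than $u$ ends at every position of $\cdots uuu\cdots$. Take such a power whose root $w$ is longest. Its maximal $|w|$-periodic interval $(s,b]$ is finite. The square of a good conjugate of $w$ ends at some $t\in[s+2|w|,s+3|w|)$. No high power ending at $t$ has a root shorter than $w$, by goodness, or as long as $w$, by maximality of the interval. This is a contradiction.

(b) The square of a good conjugate of the root ends at some $t\in[s+(E-2)\pi,s+(E-1)\pi)$, and $t<t_1$. As in (a), no high power with root of length at most $\pi$ ends at $t$. Hence $t<t_0$. If $b<t_1$, apply this to $[b+1,t_1]$ and obtain $\pi'\le\pi$. The two maximal intervals are different and overlap in at least $(E-2)\pi'$ letters. By Fine--Wilf, $(E-2)\pi'<\pi+\pi'$.

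(c) Iterate (b). The first period is less than $t_0/(E-2)\le\tau_{h-1}$, and the periods halve. The first $t_0$ letters make at most $k^3/2$ pieces. If $h=1$ then $t_0<E$ is free.

(d) A high power with root length $\pi$ overlaps some piece in at least $2\pi$ letters. Apply Fine--Wilf.
\end{proof}

Our automaton has a \textbf{clock}, which holds the number of letters read modulo a prime $p\in(k^{12},2k^{12}]$. All transitions may depend on the clock, and we omit it from state counts until the end. Actions ``at time $t$'' are performed by the transition that consumes letter $t+1$, so they may depend on that letter.

\section{Construction of Samples}
\label{sec:samples}

A \textbf{sample} is a word that may contain the wildcard $?$. It \textbf{matches} $V$ at $t$ if it fits in $V$ starting at position $t$ and its specified letters agree with $V$. Let $N(I)$ be the number of matches of a sample $I$ in $Z$.

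For a word $v$ let $\iota(v)$ be the least $i\ge1$ with $|v|\le\tau_i$. An \textbf{ambient word} of \textbf{height} $j\le D$ is one of the following:
\begin{itemize}
\item a nonempty factor of $Z$ that lies in $\W_j$ and ends freely;
\item a word $v^\infty$, where $v$ is good, a high power of a conjugate of $v$ occurs in $Z$, and $j=\iota(v)-1$.
\end{itemize}

\begin{Definition}\label{def:family}
The \textbf{family} $F$ of an ambient word of height $j$ consists of the following data. Level $0$ is \textbf{active}. The sample $?$ is its only member and its seed of every size. For $h=1,\dots,j$, let $g$ be the last active level below $h$.
\begin{itemize}
\item A \textbf{level-$h$ sample of depth} $e\ge0$ is a sample $I$ of length $(e+2)\tau_h$ with $1\le N(I)\le n/2^e$. It must arise from a $g$-seed of size $R_{2h}$ by appending wildcards and then specifying at most $e$ further letters. Thus $e\le\lambda$. The \textbf{window} of a match at $t$ is $V(t,t+(e+3)\tau_h]$.
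\item A \textbf{cluster of depth} $d$ is a set of $R^*$ disjoint matches of level-$h$ samples of depth at least $d$, inside an interval of length $k\tau_h/2$.
\item If the ambient word has a cluster, then $h$ is active and $d_h$ is the largest depth of one. Otherwise $h$ is \textbf{void} and $d_h=-1$. A \textbf{member} is a level-$h$ sample of depth at least $d_h$.
\item A sample $I$ of depth $e$ is \textbf{robust} for a factor $W$ of $Z$ of length $(e+3)\tau_h$ if $I$ matches $W$ at $0$ and no level-$h$ sample of depth $e+1$ does.
\item A \textbf{key} is a member that has depth greater than $d_h$, or is robust for a word with no period at most $\tau_h$.
\item For active $h$, an \textbf{$h$-seed of size} $R$ is a sample of length at most $2k\tau_h$ made of $R$ members followed by a key, with only wildcards between them.
\end{itemize}
The \textbf{$F$-words} are the ambient word, the words $u^\infty$ such that a high power of a conjugate of $u$ occurs in it, and all their factors.
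\end{Definition}

We also say ``member'', ``key'' and ``seed'' for matches of such samples. Erasing members other than the first turns a seed into a seed of any smaller size.

Robustness is used through the following \textbf{halving rule}. \emph{If $I$ is robust for $W$ and has a match whose window is a factor $W'\ne W$ of $Z$, then a level-$h$ sample of depth $e+1$ matches $W'$.} Indeed, choose a place where $W$ and $W'$ differ. Extend $I$ to length $|W|$ and specify that letter in each of the two ways. The two samples have disjoint sets of matches, so one of them has at most $N(I)/2$ matches. By robustness it is the one that matches $W'$.

\begin{Lemma}\label{lem:sparse}
Let $V$ be an $F$-word and $1\le h\le j$.

(a) $V$ has no level-$h$ cluster of depth $d_h+1$.

(b) No level-$h$ key lies in a factor of $V$ with a period at most $\tau_h$ and length at least $k\tau_h$.

(c) A fixed level-$h$ sample matches $V$ at no more than $k^2$ of any $\tau_h$ consecutive positions. If $h\ge2$, no factor that it matches has a period at most $\tau_{h-1}$.
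\end{Lemma}

\begin{proof}
Use induction on $h$. For $h\ge2$ every level-$h$ sample contains a level-$(h-1)$ key. If $h-1$ is active, this is the key of its seed. If $h-1$ is void, it is the depth-$0$ sample obtained by shrinking the seed. So (b) at level $h-1$ gives the second claim of (c).

Part (a) holds for the ambient word by definition. If $u^\infty$ contains a level-$h$ sample, then $|u|\ge\tau_h/k$. Its factors of length at most $k^2\tau_h$ then occur in the ambient word, and (a) follows. This also shows that all windows are factors of $Z$.

By the halving rule, a match of a key whose window fits in $V$ is of one of two kinds. Either a sample of depth greater than $d_h$ matches at the same position, or the window is one fixed word with no period at most $\tau_h$. In a factor as in (b), translates of a key by multiples of the period are of the first kind. They form a cluster forbidden by (a). This proves (b).

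Let $K_h$ be the largest number of matches of one level-$h$ key among $k\tau_h$ consecutive positions, and let $K_0=k$. A level-$h$ sample has at most $K_{h-1}$ matches among $\tau_h$ consecutive positions. Among $k\tau_h$ positions a key has at most $k$ matches of the second kind. By (a), each quarter of these positions starts fewer than $R^*$ disjoint deeper samples. So the matches of the first kind start in $4R^*(\lambda+2)$ intervals of length $\tau_h$. One more interval covers the matches whose windows do not fit. Hence $K_h\le k(5\lambda R^*)^h\le k^2$.
\end{proof}

\begin{Lemma}\label{lem:dich}
Let $h\ge1$ be active and $\tau=\tau_h$. Suppose that a member $I$ matches an $F$-word $V$ at $u$, that $u'\ge u+2\lambda\tau$, and that $V(u,u']$ contains no level-$h$ key. Then $I$ is robust for its window $W$. The least period $\pi$ of $W$ lies in $[\tau/k,\tau]$, and $V(u,u'-\tau]$ has period $\pi$.
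\end{Lemma}

\begin{proof}
Robustness and $\pi\le\tau$ hold because no key matches at $u$ inside $W$. Lemma~\ref{lem:sparse}(c) gives $\pi\ge\tau/k$. Suppose the period first fails at a letter $b\le u'-\tau$. Translate $I$ by the least multiple of $\pi$ that brings this letter into its window. The translate still ends before $b$, so it is a match. Its window differs from $W$ and ends by $u'$. The halving rule gives a key, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:count}
Let $g\le\ell\le j$, where $g$ is active and the levels in $(g,\ell]$ are void. Let $I$ be a level-$g$ member, and let $U\in\W_\ell$ be a factor of an $F$-word $V$. At most $8k^7$ positions of $U$ start, in $V$, both a match of $I$ and a $g$-seed of size at least $R_{2\ell}$. If $V=u^\infty$ and $\iota(u)\le\ell$, there are no such seeds.
\end{Lemma}

\begin{proof}
The case $\ell=0$ is trivial. Otherwise each such seed gives a level-$\ell$ key, unless it starts within $2\tau_\ell$ of the end of $V$. This is its own key if $\ell=g$, and a depth-$0$ sample if $\ell>g$. Lemma~\ref{lem:sparse}(b) now gives the last claim. It also shows that a seed starting in $U$ starts within $3k\tau_\ell$ of an endpoint of a piece. So these starts lie in $8k^3$ intervals of length $\tau_{\ell+1}$.

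For $h\in(g,\ell]$ there is no cluster of depth $0$. Splitting into quarters as above, the starts in an interval of length $\tau_{h+1}$ lie in $8R^*+2$ intervals of length $\tau_h$. Since $(8R^*+2)^D\le k$, all the starts lie in $8k^4$ intervals of length $k\tau_g$. Each contains at most $k^3$ matches of $I$.
\end{proof}

\section{Construction of Markers}
\label{sec:markers}

A marker describes a test for one position. The test begins when a simpler marker has been detected, and then verifies selected letters.

\begin{Definition}
A \textbf{task} of level $j$ is a finite prefix-free set of nonempty factors of $Z$, located at a common start. Each lies in $\W_j$ and ends freely. Some letters of their prefix tree are \textbf{marked}.

A \textbf{marker} $B$ of level $0$ is a position $x(B)=c(B)$. A marker $B$ of level $g\ge1$ consists of a marker of lower level, its \textbf{entry}, and a sequence of tasks of levels below $g$, its \textbf{stages}. Each stage has one \textbf{main} word. The main words are located consecutively, from $c(\mathrm{entry})$ to $c(B)$. Exactly $\lambda$ stages are called \textbf{principal}. We put $x(B)=x(\mathrm{entry})$.

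The \textbf{extent} of $B$ is $(x(B)-1,c(B)]$. The marker lies \textbf{on} a located word $V$ if its extent is in $V$, its entry lies on $V$, and its main words agree with $V$.
\end{Definition}

To \emph{close} a stage at $t_0$ is to end its main word at the first position at or after $t_0$ that is free relative to the start of the stage. Lemma~\ref{lem:runs}(c) will show that the word has the required level.

To \textbf{pad} a marker of level $g$, append unmarked stages for $f=g,g-1,\dots,1$. Stage $f$ is closed $2\tau_f$ letters after its start and is a task of level $f-1$. Markers of level $0$ count as padded. Entries are always padded.

Let $g\ge1$ be active in $F$, and put $\tau=\tau_g$ and $R=R_s$ with $s\le 2D+1$. We use three kinds of level-$g$ markers of family $F$ and \textbf{order} $s$.
\begin{itemize}
\item \textbf{Keyed.} Each principal stage marks a $g$-seed of size $R$.
\item \textbf{Plain.} Each principal stage marks $R+1$ disjoint members in an interval of length $k\tau/2$.
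\item \textbf{Run.} A member $I$ is robust for a word $W$ of least period $\pi\in[\tau/k,\tau]$, and $v$ is a good conjugate of $W(0,\pi]$. The principal stages together spell a suffix of $v^\infty$ of length at most $k\tau/2$. Each marks $R+1$ disjoint translates of $I$, at phases of $v$ where $W$ begins. They are followed by a stage $\{T,v\}$ with main word $T$.
\end{itemize}
All other stages consist of one word. The \textbf{anchor} of a principal stage is the position where its first marked member starts. A marker of level $0$ has every order, and has one anchor $x(B)-1$, with member $?$.

A \textbf{$g$-scrap} is a word of length at most $\tau_{g+1}$ or, if $g\ge2$, a word with a period at most $\tau_{g-1}$. A word is \textbf{$g$-short} if it is a concatenation of at most $\lambda^2$ such scraps. A $g$-short word lies in $\W_{\max(g-1,0)}$. By Lemma~\ref{lem:sparse}(c), a $g$-short $F$-word contains fewer than $\lambda^2$ disjoint members of any one level above $g$.

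\begin{Lemma}\label{lem:marker}
Let a $g$-seed of size $R_{s+1}$ match an $F$-word $V$ at $t$. Then one of the following holds.
\begin{itemize}
\item There is a padded marker $B$ on $V$ of level $g$ and order $s$, with $x(B)>t$ and $V(t,c(B)]$ $g$-short. If $g\ge1$ it is a keyed or run marker, and its entry has order $2g-1$ and belongs to the last active level below $g$.
\item All of $V$ after $t$ is $g$-short.
\end{itemize}
\end{Lemma}

\begin{proof}
For $g=0$ take position $t+1$. Let $g\ge1$ and use induction. Every member begins with a lower seed of size $R_{2g}$. So among any $\lambda^2$ disjoint members we can build an entry that starts in the first and ends before the last one ends.

Group the members of the seed, in order, into blocks of $\lambda^4R$, and use the first $2\lambda$ blocks. In each even block consider the interval from the start of its $(R+1)$-st member to the end of the block.

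Suppose that each of these intervals contains a key. Then each even block contains a seed of size $R$. Build the entry in block $1$. Let stage $a$ mark the seed in block $2a$, and close it at the end of that block. Its tail contains at most $\lambda$ disjoint members, so it ends before the next even block. This is a keyed marker.

Otherwise Lemma~\ref{lem:dich} gives $I,W,\pi$ and a $\pi$-periodic factor of length at least $\lambda^4R\tau$. The key of the seed comes after the start of this factor. By Lemma~\ref{lem:sparse}(b), the period first fails at a letter $b\le t+3k\tau$, unless $V$ ends earlier. Take a good conjugate $v$, and a power $v^m$ of length at most $4\lambda R\tau$ that holds $R+1$ disjoint translates of $I$. Place $\lambda$ consecutive copies of $v^m$ so that they end with the last copy of $v$ before letter $b$. Build the entry from $\lambda^2$ disjoint translates of $I$ just before them. The periodic factor is long enough for all this.

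The principal stages end where the copies of $v^m$ end. They end freely by Lemma~\ref{lem:runs}(a), since they involve at most $k^2$ periods. Let $T$ start after them and be closed at $b$. This is a run marker.

Finally pad the marker. The text from $t$ to its end consists of at most $3k\tau$ letters, one tail, and at most $D$ padding stages with their tails. It is therefore $g$-short. If $V$ ends during the construction, the same count gives the second alternative.
\end{proof}

Each family has a \textbf{top marker} on its ambient word. Its order is $2j+1$, and its level $g$ is the last active level. If $g=0$ it is the last position. Otherwise there are two cases.
\begin{itemize}
\item[$(\alpha)$] Some factor of length at least $k\tau_g$ contains a member and has a period at most $\tau_g$ that fails later in the ambient word. Take the last such failure. By Lemmas~\ref{lem:sparse}(b) and~\ref{lem:dich}, the construction above gives a run marker there.
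\item[$(\beta)$] There is no such factor. Take the cluster of depth $d_g$ that starts last. The block construction above, without keys, gives a plain marker.
\end{itemize}
Plain markers arise only in case $(\beta)$. A finite ambient word ends freely, so its top marker fits in it. We leave that marker unpadded. In $v^\infty$ we move the top marker to the left by a multiple of $|v|$ and pad it. Its extent then has length at most $\lambda^2k|v|$, as does every $g$-short factor of $v^\infty$ with $g<\iota(v)$.

A \textbf{wait} is an instruction to pause until a given marker is detected. It has a family, an awaited marker, and a located word called its \textbf{segment}. Each segment has a finite \textbf{interval}. There are two kinds of waits.
\begin{itemize}
\item In an \textbf{ordinary} wait the segment is a finite ambient word, the interval is the whole segment, and the top marker is awaited.
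\item In a \textbf{periodic} wait the segment is an ambient word $v^\infty$, and the interval is its last $E/2$ periods. The awaited \textbf{periodic marker} has level $\iota(v)$. Its principal stages are the last $\lambda$ copies of $v^2$, the first extended to the left by less than one period. Its entry is a translate of the padded top marker.
\end{itemize}
In a periodic marker each copy of $v^2$ has at most $\lambda$ marks, which match $v^\infty$ only at shifts divisible by $|v|$. To find them, start with all conjugates of $v$. While two remain, choose a place where they differ and keep the conjugates with the rarest letter there. Mark these places in the copy of the surviving conjugate inside $v^2$.

\begin{Lemma}\label{lem:cross}
A finite ambient word of height $j$ can be crossed by at most $2(\lambda+2)^D$ ordinary waits of height $j$, each having as its segment the part of the word not yet crossed.
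\end{Lemma}

\begin{proof}
Passing to a suffix cannot increase $(d_1,\dots,d_j)$ lexicographically. Suppose the vector is unchanged for the nonempty suffix after the top marker. Then the old case was not $(\beta)$, since no cluster of depth $d_g$ would remain. So it was $(\alpha)$, and the new case is $(\beta)$.
\end{proof}

A \textbf{program} is a finite control that alternates waits with instantaneous actions. It may look at the next letter, start a timer, assert the value of a timer, fail, or output a word. Assertions do not affect the flow of control, and the duration of every wait is asserted.

An ordinary wait is \textbf{properly started} if, after shifting time by a multiple of $p$, the coming input spells its segment at its location. For a periodic wait the input must instead spell a suffix $v^m$ of the segment with $E/2\le m<p$. The wait is \textbf{punctual} if it then ends at $c(C)$, where $C$ is the awaited marker.

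\begin{Lemma}\label{lem:program}
Let $\T$ be a task of level $j$ with $\mu$ words and marks in all. There are $\mu\lambda^{O(D)}$ waits, for markers of level at most $j$, and $\mu^2\lambda^{O(D)}E$ nonzero integers, all independent of $p$, with the following property. If $p$ divides none of the integers, then there is a program using these waits, with $\mu\lambda^{O(D)}$ instructions and $j+1$ timers, such that:

(a) Suppose the input spells $V\in\T$ at its location modulo $p$, and properly started waits are punctual. Then all assertions are true and $V$ is output at its end.

(b) If all assertions are true and $V$ is output, then exactly $|V|$ letters were read, and they agree with $V$ at its marked letters.

(c) The intervals of the waits lie after the start of $\T$. They end at most $2\tau_j$ after its longest word, and within that word if $j=0$.
\end{Lemma}

\begin{proof}
Call a node of the prefix tree a \emph{stop} if it is a leaf, a branching node, or is followed by a marked letter. At a leaf we output. At any other stop we look at the next letter, and follow the corresponding branch or fail. Let $e$ be the current node and $t$ the next stop. Measure freeness from $e$. If $t$ is free, cross to it by Lemma~\ref{lem:cross}.

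Otherwise let $a$ be the last free position before $t$, and cross to $a$. Apply Lemma~\ref{lem:runs}(b) to $[a+1,t]$ to get $\pi$, which is at most $\tau_j$ by part (d). The text between $e$ and $a$ ends in $v^{E-2}$ with $|v|=\pi$, and $v$ is good because $a$ is free. No word through $t$ ends before this period fails. So each continues after $a$ as $v^iV'V''$, where $i$ is maximal and $V'$ is the shortest prefix of the rest that ends freely and is not a prefix of $v$.

Let $\T_i$ consist of $v$ and all the words $V'$ with index $i$. Locate it at $a+i\pi$, with the marks it inherits. By Lemma~\ref{lem:runs}(c) it is a task of level $j-1$. Let $G$ consist of $0$ and those $i$ for which $\T_i$ has a mark or a word other than $v$. Our integers are $\pi$, the nonzero numbers $i-i'+r$ with $i,i'\in G$ and $|r|\le E$, and the integers of the subtasks.

Start a timer at $a$, and cycle through $G$ in order of residues modulo $p$, beginning with $0$. At $i$ run the program for $\T_i$. If it outputs some $V'$, assert that the timer is $i\pi+|V'|$ and continue from the node after $V'$. If it outputs $v$, advance $m=(i'-i-1)\bmod p$ periods to the next index $i'$. If $m<E/2$, then $m=i'-i-1$ and we cross $v^m$ by ordinary waits. Otherwise we use the periodic wait ending at $a+i'\pi$. Which of these precedes $\T_{i'}$ depends only on $G$.

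When all durations are correct, the program for $\T_i$ runs exactly on the periods with index congruent to $i$. The elements of $G$ have distinct residues, so (a) follows by induction. In (b), the last assertion fixes the number of periods. Each earlier subtask was therefore run at its own location, and verified its marks. Part (c) holds because $E-2$ periods precede $a$, and each level of recursion overhangs by at most one period.

If a loop is left before $t$, the next loop has at most half the period, by Lemma~\ref{lem:runs}(b). So there are $O(\lambda\mu)$ loops, and their subtasks have $O(\lambda\mu)$ words and marks in all. The bounds follow by induction on $j$.
\end{proof}

The program of a marker runs the programs of its stages in order. It fails if a stage begins at the wrong clock value or outputs a word other than its main word. A seed specifies $\lambda^{O(D^2)}$ letters, so this program has $\lambda^{O(D^2)}$ instructions.

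The \textbf{range} of a marker $B$ of level $g\ge1$ is $(c(\mathrm{entry}),c(B)]$ if $B$ is padded, and $(c(\mathrm{entry}),c(B)+2\tau_g]$ otherwise. Markers of level $0$ have empty range. By Lemma~\ref{lem:program}(c) and induction, the range contains the intervals of all waits of $B$ and the ranges of their markers. This is the purpose of padding: each padding stage covers the overhang of the stages before it.

Call a marker of family $F$ \textbf{$\ell$-fit} if it is not periodic, its level is some $g\le\ell$, the levels in $(g,\ell]$ are void levels of $F$, and its order is at least $2\ell$. Top markers are $j$-fit, and entries of level-$g$ markers are $(g-1)$-fit.

\begin{Definition}\label{def:suspect}
Let $M$ be a non-periodic marker of family $F$, level $g$ and order $s$. Fix an anchor of $M$, with member $I$. A position $u$ of an $F$-word $V$ is \textbf{suspect} for this anchor if $I$ matches at $u$, and either a $g$-seed of size $R_s$ starts at $u$ or $u$ is near the end of $V$. Here ``near'' means within $2E\tau_g$ if $V$ is finite, and within $2k\tau_g$ if $V$ is infinite.
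\end{Definition}

If $M$ is $\ell$-fit, Lemmas~\ref{lem:sparse} and~\ref{lem:count} show that at most $k^8$ suspects lie in a given factor from $\W_\ell$ or near the end of $V$. In $v^\infty$ there are no members of level above $\iota(v)$, so the suspects near the end lie in the last $2k^2$ periods.

\section{Word Separation from Markers}
\label{sec:sep}

The automaton runs the program of the level-$D$ task $\{X\#,Y\#\}$, which we call the \textbf{root}. It carries out each wait by a recursive procedure that watches several markers at once.

A \textbf{list} of level $\ell$ consists of segments with disjoint intervals, together with markers of level at most $\ell$. The markers lie on these segments, inside their intervals, and have disjoint extents. A wait of the root calls Algorithm~\ref{alg:watch} on the level-$D$ list made of its segment and its marker.

Each wait has its own family. If the wait occurs in the program of $B$, its family is a \emph{child} of the family of $B$. Every word of a child family is a word of its parent. The families in a list will form a chain under ancestry, so we may speak of \textbf{older} and \textbf{younger} ones. In a list $\B$ of level $\ell\ge1$, let $A^-$ be the entry of $A$ if $A$ has level $\ell$, and $A$ itself otherwise.

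The tests of a young family may pass very often in the words of an older family, and would keep interrupting it. So we stop watching younger markers while an older program runs. That program may have been started by mistake and may never end. To stop it in time we add markers of its own family, as follows.\\

\noindent\textbf{Return markers.} Fix $A\in\B$, and let $A'$ be the preceding marker on its segment, if there is one. The \emph{gap} of $A$ runs from $c(A'^-)$, or from the start of the interval, to $z=x(A)-1$. Consider the families older than that of $A$ which have a marker of level $\ell$ in $\B$. For such a family $F$, a \emph{candidate} is a seed of size $R_{2\ell-1}$, at the last active level of $F$ below $\ell$, that starts in the gap. It is \emph{eligible} if Lemma~\ref{lem:marker} turns it into a marker that ends at or before $z$.

Among the families not yet served, choose an eligible candidate with the largest start $t$. Its marker is the \textbf{return marker} of $(A,F)$. It belongs to $F$ and is $(\ell-1)$-fit. Put $t_F=t$, replace $z$ by $t$, and repeat as long as possible.

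The \textbf{exposed} positions of $(A,F)$ are those in $[t_F,x(A))$ if $F$ was served. Otherwise they are those in $[x(A'),x(A))$, or all positions of the segment before $x(A)$ if there is no $A'$. If an ineligible candidate starts before $z$, the text from its start to $z$ lies in $\W_{\ell-1}$, by Lemma~\ref{lem:marker}. So does the extent of $A'^-$. Hence the exposed starts of these seeds lie in at most $D+3$ factors from $\W_{\ell-1}$.

This also holds on a segment $v^\infty$. There, a family with one such seed has one in every period. Each return marker therefore starts within $(\lambda^2k+1)|v|$ of the current $z$. Over all levels, the markers stay in the right half of the interval of the original wait. So when there is no $A'$, every family that has such a seed is served.\\

\noindent\textbf{Derived lists.} The list $\B^-$ of level $\ell-1$ has the same segments as $\B$. Its markers are all the $A^-$ and all the return markers. For a marker $B\in\B$ of level $\ell$ and a wait $w$ in its program, form $\B^{B,w}$ from $\B^-$ in three steps.
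\begin{enumerate}
\item Remove the markers whose families are younger than that of $B$.
\item Delete the range of $B$ from its segment, splitting the segment in two. Remove the markers that meet the range, and any segment left without markers.
\item Add the segment and the marker of $w$.
\end{enumerate}

The following properties pass from each list to its derived lists. The intervals are disjoint, and no range meets another segment. Only an awaited marker can be unpadded, and it is last on its segment. A segment carrying a marker of $F$ is an $F$-word. In $\B^{B,w}$, every marker other than that of $w$ is $(\ell-1)$-fit, and the segment of $w$ is a word of its family.

\begin{algorithm}[tb]
\caption{\textsc{Watch}$(\B)$}\label{alg:watch}
\begin{algorithmic}[1]
\STATE \textbf{Input:} a list $\B$ of level $\ell$. \textbf{Output:} a report of one marker, which ends the call.
\STATE If $\ell=0$, report $A$ at the first later time congruent to $x(A)$ modulo $p$ for some $A\in\B$.
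\STATE If $\ell\ge1$, begin in the idle mode.
\STATE \textbf{Idle mode:} call \textsc{Watch}$(\B^-)$.
\STATE \textbf{Mode $B$:} run the program of $B$, calling \textsc{Watch}$(\B^{B,w})$ for each wait $w$. If the program finishes, report $B$. If it fails, become idle.
\STATE \textbf{When the lower call reports}
\STATE \quad the marker of the current wait: continue the program;
\STATE \quad $A^-$ with $A$ of level $\ell$: enter mode $A$ from its beginning;
\STATE \quad $A^-$ with $A$ of level below $\ell$: report $A$;
\STATE \quad a return marker: become idle, with a new lower call.
\end{algorithmic}
\end{algorithm}

A list has at most $D+1$ families, and hence at most $(D+2)^{D+1}$ markers. It has $\lambda^{O(D^2)}$ derived lists. So there are $\lambda^{O(D^3)}$ lists in all, and \emph{none of them depends on $p$}.\\

\noindent\textbf{The large prime.} To \emph{isolate $M$ in} a set of positions of a word is to require $p\nmid u-u_0$ for every anchor $u_0$ of $M$ and every suspect $u\ne u_0$ for it in that set. We impose the following conditions on all lists, where $\ell$ is the level of the list.
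\begin{enumerate}
\item[(I1)] For the list called by a wait, isolate each non-periodic marker in the whole segment of that wait.
\item[(I2)] For each padded $B$ of level $\ell\ge1$, isolate $B^-$ in the extent of $B$, within the segment of $B$.
\item[(I3)] For each $A$, and each $B$ of level $\ell\ge1$ from an older family $F$, isolate $B^-$ in the exposed positions of $(A,F)$, within the segment of $A$.
\item[(I4)] The prime $p$ divides none of the integers from Lemma~\ref{lem:program}. The markers in a list of level $0$ are distinct modulo $p$.
\end{enumerate}
Each isolation involves at most $k^9$ integers, by the remark after Definition~\ref{def:suspect}. For a periodic wait in (I1) we also use the last claim of Lemma~\ref{lem:count}. In every case the suspects lie in the interval of the segment. Altogether there are at most $k^{11}$ nonzero integers, each of absolute value at most $n^2$. By Theorem~\ref{thm:iso} they exclude at most $2\lambda k^{11}$ primes. By the Prime Number Theorem some $p\in(k^{12},2k^{12}]$ remains, and we fix it.\\

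\noindent\textbf{The small primes.} Timers are stored modulo a small prime $q$, and a program fails when an assertion is false modulo $q$. We choose one $q$ for each stage of each mode of each list, working upward through the levels. An execution of a stage is \textbf{honest} if all its assertions are true as integers.

Choose each $q$ independently among the first $8\lambda$ primes. Fix a mode, a starting time, and one of the inputs $X\#\#$ and $Y\#\#$. Until an assertion fails, the behavior of the mode does not depend on its own small primes. By Theorem~\ref{thm:iso}, a dishonest stage survives its first false assertion with probability at most $1/4$. So the probability that the program finishes with no honest principal stage is at most $4^{-\lambda}$. There are fewer than $4^\lambda$ choices of time and input. We may therefore fix the small primes so that
\begin{equation}\label{eq:honest}
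\textrm{on both inputs, every marker program that finishes has an honest principal stage.}
\end{equation}
The root may use any small prime.

A call of Algorithm~\ref{alg:watch} stores its mode, one instruction, at most $D+1$ timers, and the state of \emph{one} lower call. So each level multiplies the number of states by $\lambda^{O(D^2)}$. With the clock, the automaton has at most $p\,\lambda^{O(D^3)}\le2k^{13}$ states. The appendix shows that it separates $X$ and $Y$.

\section{Conclusion}

Because most primes isolate a given element of a small set, one modular counter can serve every scale of a recursive search. This gives separating automata with $\exp(\tilde O(\log^{3/4}n))$ states. We have not determined the order of $S(n)$, and in particular we do not know whether it is polylogarithmic. The exponent $3/4$ comes from balancing the clock, of size $n^{O(1/D)}$, against the control, of size $(\log n)^{O(D^3)}$. A control of size $(\log n)^{O(D)}$ would give the exponent $1/2$.

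\appendix

\section{Proof of Theorem~\ref{thm:main}}

Throughout, the input is $X\#\#$ or $Y\#\#$. A call \textbf{follows} a located word $V$ if, after shifting time by a multiple of $p$, it begins at a position of $V$ and the input agrees with $V$ from there to the end of $V$. We then measure time by the positions of $V$. A call is \textbf{live} at $t$ if it began before $t$ and has not reported before $t$.

We prove three lemmas by simultaneous induction on $\ell$, in the order stated.

\begin{Lemma}\label{lem:W}
WAITING: In a call of level $\ell\ge1$, every properly started wait is punctual. That is, the lower call reports the awaited marker $C$ at $c(C)$. The same holds for the root, regarded as level $D+1$.
\end{Lemma}

\begin{Lemma}\label{lem:S}
LOCALIZATION: Suppose a call of level $\ell$ follows an $F$-word $V$ from time $s$. Suppose it reports a non-periodic marker $M$ of family $F$ at a time $s'$ in $V$. Then there are an anchor $u_0$ of $M$ and a suspect $u\in[s,s')$ for it with $u\equiv u_0\pmod p$. If $u=u_0$ and $M$ lies on $V$, then $s'=c(M)$.
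\end{Lemma}

\begin{Lemma}\label{lem:C}
DETECTION: Suppose a call of level $\ell$ follows the segment of a marker $A$ in its list and is live at $x(A)$. Then it reports $A$ at $c(A)$.
\end{Lemma}

For $\ell=0$, Lemma~\ref{lem:S} holds with $u=s'-1$, and Lemma~\ref{lem:C} follows from (I4). Now let $\ell\ge1$.

\begin{proof}[Proof of Lemma~\ref{lem:W}]
The lower call follows the segment of the wait. By Lemma~\ref{lem:C} at level $\ell-1$, it suffices to show that it reports nothing before $x(C)$.

Suppose it reports a non-periodic marker $M$ before $x(C)$. Lemma~\ref{lem:S} and (I1) give $u=u_0$, where $u<x(C)$ lies in the interval of the wait. But the anchors of $C$ are at least $x(C)-1$, which exceeds $u$. The other markers lie on other segments. This is a contradiction.

Suppose instead that $C$ is periodic and is reported early. By \eqref{eq:honest} and Lemma~\ref{lem:program}(b), the marks of one of its stages match $v^\infty$ at a nonzero shift. This shift is divisible by $|v|$ by the choice of marks, and by $p$ because of the clock check. Since $p\nmid|v|$, its absolute value is at least $p|v|$. But the wait began fewer than $p$ periods before its end.
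\end{proof}

By Lemma~\ref{lem:program}(a) we now have the following fact at all levels up to $\ell$.
\begin{itemize}
\item[$(*)$] If a stage begins at the right clock value and the input spells one of its words, then it outputs that word at its end, without interruption.
\end{itemize}

\begin{proof}[Proof of Lemma~\ref{lem:S}]
If $M$ has level below $\ell$, apply the lemma to the lower call that reported it. Otherwise the program of $M$ has finished, and by \eqref{eq:honest} it had an honest principal stage. The marks of this stage match $V$ at a shift divisible by $p$. Let $u$ be its shifted anchor. The last claim of the lemma follows from $(*)$. It remains to show that $u$ is suspect. This is immediate for a keyed marker.

Let $M$ be a plain or run marker, let $\tau=\tau_\ell$, and let $u'$ be the start of the last of the $R+1$ marked members. Assume $u$ is not near the end of $V$. Then $V$ contains the interval $(u',u'+(k+1)\tau]$. If this interval contains a key, then the first $R$ members and that key form a seed at $u$, as required. Otherwise Lemma~\ref{lem:dich} shows that $V(u',u'+k\tau]$ has the least period of the window at $u'$, which is at most $\tau$. We show that this is impossible.

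Let $M$ be a run marker. By the halving rule the window at $u'$ is $W$. So the input continues periodically through the remaining principal stages and one more copy of $v$. By $(*)$ the stage $\{T,v\}$ outputs $v$, and the program fails.

Let $M$ be plain, so that case $(\beta)$ holds. We have a factor of length $k\tau$ that contains a member and has a period at most $\tau$. As in the proof of Lemma~\ref{lem:sparse}, it occurs in the ambient word. By $(\beta)$, from every occurrence its period persists to the end of the ambient word. For an infinite ambient word this contradicts Fine--Wilf, since the period of that word exceeds $\tau$.

So the ambient word is finite and ends freely, and every occurrence starts within $E\tau$ of its end. If $V$ is a factor of the ambient word, then $u$ is near the end of $V$, contrary to assumption. Otherwise $V$ comes from a high power in the ambient word, with root of length at least $\tau/k$. Our factor then occurs in the first half of this power. By Fine--Wilf the period of the power also persists to the end. So the ambient word does not end freely, a contradiction.
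\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:C}]
Let $V$ be the segment of $A$, and let $s_0$ be the start of the call. We treat the markers on $V$ from left to right, so the lemma holds for those before $A$. All of them end before $x(A)$. Since the call is live at $x(A)$,
\begin{equation}\label{eq:start}
s_0\ge x(B)\quad\textrm{for every marker $B$ before $A$ on $V$.}
\end{equation}

\emph{Step 1.} Suppose that mode $B$ is entered before $x(A)$, where the family of $B$ is not younger than that of some marker on $V$. Apply Lemma~\ref{lem:S} to the lower call that reported $B^-$. We claim that the resulting suspect $u$, if it lies in the interval of $V$, differs from $u_0$.

Otherwise $B$ lies on $V$, because intervals are disjoint. Then $B^-$ was reported at $c(B^-)<x(A)$, so $B$ comes before $A$. By $(*)$ the call reports $B$ at $c(B)<x(A)$, a contradiction.

\emph{Step 2.} If $B$ comes before $A$ on $V$, then mode $B$ is not entered before $c(B)$. Otherwise \eqref{eq:start} puts the suspect $u$ in the extent of $B$, and Step 1 contradicts (I2).

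Consider now the lower call that is live at $x(M)$, where $M$ is $A^-$ or a return marker in the gap of $A$. Suppose the current mode is $B$. If $B$ comes before $A$ on $V$, the lower call began after the range of $B$, and $M$ also lies after that range. If $B$ is $A$ or comes later, both precede the range. If $B$ is on another segment, $V$ is not cut. So in every mode $M$ avoids the deleted range, and the lower call follows the part of $V$ that carries $M$. By Lemma~\ref{lem:C} at level $\ell-1$:
\begin{itemize}
\item[$(\dagger)$] That lower call reports $M$ at $c(M)$, unless the mode belongs to a family older than that of $M$.
\end{itemize}

\emph{Step 3.} At $x(A)$ the mode does not belong to a family older than that of $A$. Suppose it is mode $B$, of an older family $F$. It was entered at a time $s'<x(A)$, when a lower call begun at a time $s$ reported $B^-$.

Suppose first that $F$ was not served, or that $s\ge t_F$. By \eqref{eq:start}, the suspect $u\in[s,s')$ given by Lemma~\ref{lem:S} is exposed. Step 1 then contradicts (I3).

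So $(A,F)$ has a return marker $M$, and $s<t_F<x(M)\le c(M)<x(A)$. If $x(M)\le s'$, the lower call begun at $s$ is live at $x(M)$. It watches $B^-$, so its mode is not older than $F$. By $(\dagger)$ it reports $M$ rather than $B^-$, a contradiction. If $s'<x(M)$, the mode at $x(M)$ is $B$. By $(\dagger)$ the marker $M$ is reported at $c(M)$, which ends mode $B$ before $x(A)$. This is again a contradiction.

\emph{Step 4.} By Step 3 and $(\dagger)$, the lower call reports $A^-$ at $c(A^-)$. If $A$ has level below $\ell$, we are done. Otherwise mode $A$ begins at that time, and by $(*)$ it reports $A$ at $c(A)$.
\end{proof}

\noindent\textbf{Theorem~\ref{thm:main}}~~\textit{$S(n)\le \exp\big(O\big((\log n)^{3/4}(\log\log n)^{1/4}\big)\big)$.}

\begin{proof}
By Lemma~\ref{lem:W} and Lemma~\ref{lem:program}(a), the root outputs $X\#$ on input $X\#\#$, and $Y\#$ on input $Y\#\#$. Record the output in the state. The two inputs then lead to different states. Hence so do $X$ and $Y$, and declaring the state reached on $X$ to be the only accepting state separates them.

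The automaton has at most $2k^{13}$ states, and
$$\log k=O(\lambda/D)=O\big(\lambda^{3/4}(\log\lambda)^{1/4}\big).$$
Since $|Z|\le 2\max(|X|,|Y|)+2$, the bound on $S$ follows.
\end{proof}

\end{document}
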